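\documentclass[12pt]{article}

\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\tU}{\widetilde{\mathcal{U}}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\ad}{\mathrm{ad}\,}
\newcommand{\Dil}{\mathrm{Dil}}
\newcommand{\Spec}{\mathrm{Spec}\,}

\title{Bundles on trees of surfaces: \\ stable reduction and compact moduli}
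\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Let $X\to S$ be a smooth projective family of connected surfaces, with
relative polarization $H$, over a smooth connected quasi-projective complex
variety. (The main case is that of a single surface; the base is needed only
for deformation invariance.) Let $G$ be a connected reductive group. For an
$S$-scheme $T$ put $X_T=X\times_S T$, and let $F_G(T)$ be the groupoid of
$G$-bundles defined outside a closed subset of $X_T$ which is finite over $T$.
Isomorphisms are also defined outside such a subset.

This is the codimension two version of the functor studied by Baranovsky in
\cite{B1}. He proves that the codimension three version is an algebraic stack,
and points out that in codimension two it is not. Codimension two, however, is
where bundles on a surface degenerate. We replace $F_G$ by an algebraic stack
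which remembers how they do it.

\bigskip
\noindent
\textbf{Definition.} To \textit{attach a bubble} to a surface at a smooth
point is to blow up the point and glue a projective plane, along a line, to the
exceptional curve. A \textit{tree} $W$ is obtained from a geometric fiber $X_s$
by finitely many such operations. It has a contraction $\pi:W\to X_s$, and its
singular locus is a disjoint union of \textit{double lines}. A \textit{bubble
bundle} is a $G$-bundle $P$ on a tree which is trivial on every double line.
Its restriction to the proper transform of $X_s$ descends to a bundle $P_0$ on
$X_s$, the \textit{root}. A bubble bundle is \textit{stable} if every bubble on
which it is trivial has at least two further bubbles attached directly to it.

\bigskip
\noindent
Let $\cB_G$ be the stack of stable bubble bundles (families of trees are defined
in Section 2). Discarding the bubbles gives a morphism $\cB_G\to F_G$.
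Throughout, $R=k[[\varpi]]$ with $k\supset\bC$ algebraically closed, and $K$ is
the fraction field of $R$.

\begin{theorem}
\label{main}
(i) $\cB_G$ is an algebraic stack, locally of finite type over $S$, with
separated and quasi-compact diagonal, and contains $Bun_G(X/S)$ as an open
substack. It is the truncation of a derived stack which is quasi-smooth over
$S$, of virtual dimension $-\chi(W,\ad P)$. At a point where
$H^2(X_s,\ad P_0)=0$ it is smooth over $S$, and the complement of $Bun_G(X/S)$
is a normal crossing divisor.

(ii) The morphism $\cB_G\to F_G$ satisfies the valuative criterion of
properness. That is, given a $K$-point of $\cB_G$ and an extension to $R$ of
its image in $F_G$, after a finite extension of $R$ there is a compatible
$R$-point of $\cB_G$, and it is unique up to unique isomorphism.
\end{theorem}

To get compact moduli spaces we impose slope semistability on the root. Fix
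a faithful representation $G\subset GL(r)$, and let $E$ denote the vector bundle
associated with $P$. The \textit{total charge} of $P$ is the sum of the numbers
$c_2(E)$ over the components of $W$.

\begin{theorem}
\label{moduli}
Let $G$ be semisimple and let $\cB^\mu\subset\cB_G$ be the open substack of
objects of total charge $c$ with slope semistable root.

(i) $\cB^\mu$ is of finite type and universally closed over $S$, and has affine
diagonal.

(ii) There is an open substack $\cB^{ss}\subset\cB^\mu$ with a good moduli
space $\overline{M}$, which is proper over $S$, and projective if $S$ is a
point. All objects with slope stable root belong to $\cB^{ss}$. They lie over an
open subspace of $\overline{M}$ whose preimage is a separated Deligne--Mumford
stack.

(iii) Let $\mathbf{B}^\mu$ be the derived enhancement of $\cB^\mu$. A perfect
complex on $\mathbf{B}^\mu$ has finite dimensional total cohomology on each
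fiber $\mathbf{B}^\mu_s$, $s\in S(\bC)$, and its Euler characteristic does not
depend on $s$.
\end{theorem}

So for every semisimple group the moduli space of slope stable $G$-bundles on
a surface has a projective compactification by genuine $G$-bundles. The
underlying stack carries a universal bundle and a perfect obstruction theory.
Applied to determinant line bundles, part (iii) defines deformation invariant
$K$-theoretic Donaldson numbers for every such group, with no coprimality
assumption.

There is also a local statement. A bundle on $\bP^2$ is \textit{framed} if it is
trivialized along the line at infinity. Let $Bun^c_G$ be the moduli space of
framed $G$-bundles with $c_2(E)=c$, and $\cU^c_G$ its closure in the affine ADHM
space of rank $r$ and charge $c$. For $G$ simple and simply connected this is,
up to normalization, the Uhlenbeck space of Braverman, Finkelberg and Gaitsgory
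\cite{BFG}.

\begin{theorem}
\label{resolution}
For every $G$, framed stable bubble bundles of total charge $c$ on $\bP^2$
form a smooth Deligne--Mumford stack $\tU^c_G$. It has a proper morphism onto
$\cU^c_G$ which is an isomorphism over $Bun^c_G$ and is equivariant for $G$ and
for the affine transformations of the plane. The complement of $Bun^c_G$ is a
normal crossing divisor, and the coarse space is projective over $\cU^c_G$.
\end{theorem}

For vector bundles, an obstruction theory and a resolution of the ADHM space
are provided by torsion free sheaves, cf. \cite{Mo}, \cite{Na}. For general $G$
there are compactifications by sheaves with additional structure \cite{GS},
\cite{Sch}, and spaces of Uhlenbeck type \cite{Bal}, \cite{BFG}; see also
\cite{Li}, \cite{B2} for vector bundles. As far as we know, no perfect
obstruction theory on these spaces, and no modular resolution of $\cU^c_G$, was
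available for a general group.

Bubble trees come from gauge theory, cf. \cite{Tau}, \cite{Fe}, \cite{C}. The
closest algebraic work is that of Markushevich, Tikhomirov and Trautmann
\cite{MTT}, continued in an example in \cite{Tr}. They announce, with sketches
of proofs, a separated algebraic space of rank two bundles on trees, proper in
special cases such as $\bP^2$. Their limit bundles can be nontrivial on the
double lines, and they pose the problem of finding limits which are trivial
there. Theorems \ref{main} and \ref{moduli} solve this problem, in any rank and
for principal bundles. Triviality on the double lines is also what makes the
bubbles unobstructed and makes $G$-structures extend to them.

The idea behind Theorem \ref{main}(ii) is the following. Up to free summands, a
singularity of a one-parameter family of bundles is determined by a module of
finite length, as in \cite{Ho}. From this module we write down an ADHM datum,
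which is a point of a cone specializing to the vertex. Dividing it by a suitable
scalar produces the next bubble and lowers a numerical invariant.

Sections 2--3 prove Theorem \ref{main}(i), and Sections 4--5 prove Theorem
\ref{main}(ii), by reduction to vector bundles. Section 6 treats framed bundles
and finds a relatively ample line bundle. Theorem \ref{moduli} is proved in
Sections 7--8.

\section{Trees of surfaces.}

Let $Y\to T$ be a flat family of surfaces, $\sigma$ a section of its smooth
locus and $t$ a function on $T$. Blow up $\sigma\times 0$ in $Y\times\bA^1$ and
restrict the resulting family over $T\times\bA^1$ to the graph of $t$. We call
the result the \textit{expansion} $Y[\sigma,t]$ with center $\sigma$ and
parameter $t$. It is flat over $T$, projective over $Y$ and compatible with base
change. A fiber is unchanged if $t\neq0$ and acquires a bubble if $t=0$. If
$z_1,z_2$ are relative \'etale coordinates vanishing on $\sigma$, then
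$z_i'=z_i/t$ are affine coordinates on the new plane, and along the new double
line the family has the local equation
\begin{equation}
\label{node}
z_i\cdot(1/z_i')=t .
\end{equation}

\bigskip
\noindent
\textbf{Definition.} A \textit{family of trees} over $T$ is an algebraic space
$\pi:W\to X_T$ which, \'etale locally on $T$, is isomorphic to an iterated
expansion of $X_T$. Isomorphisms are required to commute with $\pi$. The stack
of such families is denoted by $\fT$.

\bigskip
\noindent
These are the degenerations of Fulton and MacPherson \cite{FM}. For a single
surface the stack $\fT$ is due to Kim, Kresch and Oh \cite{KKO}; we include a
proof since we need the relative case. Put $T_0=S$, $W_0=X$, and let $W_{n+1}$
be the tautological expansion of $W_n$ over $T_{n+1}=W_n^{sm}\times\bA^1$, where
$W_n^{sm}$ is the smooth locus of $W_n\to T_n$. Then $T_n$ parametrizes
expansions in $n$ steps, and the parameters give a smooth morphism
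$(t_1,\dots,t_n):T_n\to\bA^n_S$. The non-smooth locus of $W_n\to T_n$ is a
disjoint union of $\bP^1$-bundles over the divisors $t_i=0$.

\begin{prop}
\label{trees}
$\fT$ is an algebraic stack, smooth of relative dimension zero over $S$, with
separated and quasi-compact diagonal and affine stabilizers. The morphisms
$T_n\to\fT$ are smooth and jointly surjective. Trees with at least one bubble
form a normal crossing divisor, whose local branches correspond to the double
lines.
\end{prop}
\textit{Proof.} The isomorphisms between two iterated expansions $W$, $W'$
form an open subscheme of the Hilbert scheme of $W\times_{X_T}W'$. Both families
are polarized by combinations of $H$ and the tautological line bundles of the
blow-ups. An isomorphism of fibers permutes the nontrivial tautological bundles,
so its graph has one of finitely many Hilbert polynomials. This gives the
assertion on the diagonal. The identity component of a stabilizer preserves a
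polarization, hence is affine.

It remains to see that $T_n\to\fT$ is smooth at each closed point. Let
$W\to X_s$ be the corresponding tree. Flat deformations of $W\to X$ satisfy
Schlessinger's conditions and $T_n$ is smooth over $S$. By the usual versality
criterion it suffices to show that every first order deformation
$W'\to X_s\times\Spec\bC[\epsilon]$ comes from a tangent vector to $T_n$.

The two normal bundles of a double line $\ell$ are $\cO(-1)$ and $\cO(1)$, so
$\mathcal{E}xt^1(\Omega_W,\cO_W)=\bigoplus_\ell\cO_\ell$. By \eqref{node},
varying the $t_i$ gives all sections of this sheaf. We may therefore assume that
$W'$ is locally trivial. Then it is glued from deformations of the components
along deformations of the double lines. A deformation of a blown up smooth
surface is the blow-up of a deformation along sections. After blowing down, the
first component maps isomorphically to $X_s\times\Spec\bC[\epsilon]$, and each
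of the other components is a deformation of a plane with a line, mapped to a
section. Such a pair is rigid, and its automorphism group maps smoothly onto
that of the line. Hence $W'$ is obtained by moving the centers of the
expansions.

Finally, the relative dimension is zero because $S$ is open and dense in
$\fT$. $\square$

\bigskip
\noindent
As for nodal curves, \eqref{node} identifies the normal bundle of the branch
corresponding to $\ell$ with the direct image of the tensor product of the two
normal bundles of $\ell$.

\section{Bundles on trees, deformations and obstructions.}

The variety $GL(r)/G$ is affine, so it is the closed orbit of a vector $\theta$
in a representation $\Theta$ of $GL(r)$. As in \cite{B1}, we view a $G$-bundle
as a vector bundle $E$ with a \textit{$G$-structure}, i.e. a section of the
associated bundle $\Theta_E$ with values in this orbit. A section of $\Theta_E$
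which is a $G$-structure on a schematically dense open set is one everywhere.
On a connected projective variety, $P$ is trivial if and only if $E$ is, since
maps to the orbit are constant. On a flat projective family, the $G$-structures
on a given $E$ are represented by an affine scheme of finite type over the base.

If a vector bundle $E$ on $\bP^2$ is trivial on a line, then, cf. Chapter 2 of
\cite{Na},
\begin{equation}
\label{vanish}
H^0(E(-m))=0\ \ (m\geq1),\qquad H^2(E(-1))=0,\qquad h^1(E(-1))=c_2(E),
\end{equation}
and $c_2(E)=0$ only if $E$ is trivial. A bundle on a blow-up which is trivial on
the exceptional line descends to the original surface. So a bubble bundle gives,
for every bubble, a bundle on a plane which is trivial on a line. We call its
$c_2$ the charge of the bubble. For a double line $\ell$ let $W_\ell$ be the
union of the bubbles beyond $\ell$, and $c(\ell)$ the sum of their charges. The
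\textit{bubble cycle} on $X_s$ is $\xi=\sum c(\ell)[\pi(\ell)]$, the sum being
over the double lines on the proper transform of $X_s$.

\begin{lemma}
\label{push}
Let $E$ be a vector bundle on a tree, trivial on the double lines. There is an
exact triangle
$$
\cH[-1]\to R\pi_*E\to E_0,
$$
where $\cH$ is a sheaf of finite length with cycle $\xi$. In particular
$H^2(W,E)=H^2(X_s,E_0)$.
\end{lemma}
\textit{Proof.} Restrict $E$ to the proper transform of $X_s$. The derived
direct image of the restriction is $E_0$. The kernel of the restriction map has
a filtration with one quotient for each bubble, namely the restriction of $E$ to
that bubble twisted by minus its attaching line. By \eqref{vanish} this quotient
has only $H^1$, of dimension equal to the charge. $\square$

\bigskip
\noindent
\textit{Proof of Theorem \ref{main}(i).} The derived stack of $G$-bundles on the
universal tree is a mapping stack. It is algebraic and locally of finite type
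over $\fT$, with relative tangent complex $R\Gamma(W,\ad P)[1]$, cf. \cite{HP}.
By the description of $G$-structures its truncation has affine diagonal over
$\fT$. The tangent complex lies in degrees $[-1,1]$, so the stack is
quasi-smooth, of the stated virtual dimension by Proposition \ref{trees}.

Triviality on the double lines is an open condition. Where it holds, we have
$c(\ell)=r-\chi(W_\ell,E)$, so $c(\ell)$ is locally constant as long as $\ell$
persists. Stability is equivalent to the inequalities
\begin{equation}
\label{stable}
c(\ell)>0,\qquad c(\ell)>c(\ell')\ \textrm{ whenever $\ell'$ lies beyond $\ell$}.
\end{equation}
Hence it is open too. If $H^2(X_s,\ad P_0)=0$, then $H^2(W,\ad P)=0$ by Lemma
\ref{push}, so $\cB_G\to\fT$ is smooth at this point. The last assertion now
follows from Proposition \ref{trees}. $\square$

\bigskip
\noindent
Trees with a locally constant integer label on each double line form a stack
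\'etale over $\fT$. On it, let $D_m$ be the union of the boundary branches with
label $m$. The labels $c(\ell)$ map $\cB_G$ to this stack, and we denote by
$\cO(D_m)$ the pullback of the corresponding line bundle.

\section{Poles and rescaling.}

From now on we replace $R$ by a finite extension whenever convenient. A
\textit{punctured bundle} on a flat family of surfaces over $R$ is a bundle on
the complement of finitely many smooth closed points of the special fiber. When
we speak of a framed punctured bundle on $\bP^2_R$, the punctures are assumed to
be off the line at infinity $\ell_\infty$.

\subsection{Absence of poles}

\begin{lemma}
\label{poles}
(i) Let $E$ be a framed punctured vector bundle on $\bP^2_R$. A section of $E_K$
whose restriction to $\ell_\infty$ is integral extends to a section of $E$.

(ii) Let $W\to Y$ be an iterated expansion, with nonzero parameters, of a smooth
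surface over $R$. Let $E$ be a punctured vector bundle on $W$, trivial on the
double lines. A section of $E$ defined outside the bubbles extends to a section
of $E$.
\end{lemma}
\textit{Proof.} (i) If the section $s$ had a pole of order $m>0$, then
$\varpi^ms$ would reduce to a nonzero section on the special fiber vanishing on
$\ell_\infty$. A bundle on a smooth surface extends across punctures, so this
contradicts \eqref{vanish}.

(ii) By induction it is enough to treat one expansion, i.e. the blow-up of an
ideal $(z_1,z_2,t)$. The exceptional Cartier divisor is $D=\bP^2_{R/t}$, and
$\cO(D)|_D=\cO(-1)$. Let $m\geq0$ be minimal such that the section extends to
$E(mD)$. If $m>0$ we get a nonzero section of $E(-m)|_D$. But this sheaf is
filtered by copies of $E(-m)|_{\bP^2_k}$, which has no sections by
\eqref{vanish}. $\square$

\bigskip
\noindent
We apply the lemma to $\mathcal{H}om(E,E')$ and to $\Theta_E$. In case (i) it
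shows that isomorphisms and $G$-structures which respect the framings extend
from the generic fiber. In case (ii) it shows that isomorphisms, $G$-structures
and idempotent endomorphisms extend across the bubbles.

\subsection{ADHM data}

An \textit{ADHM datum} consists of locally free modules $V$, $C$ and maps
$B_1,B_2:V\to V$, $I:C\to V$, $J:V\to C$ with $[B_1,B_2]+IJ=0$. It defines a
complex $V(-1)\stackrel{a}{\to}V^{2}\oplus C\stackrel{b}{\to}V(1)$ on $\bP^2$,
given on the affine plane by
$$
a=(B_1-z_1,\ B_2-z_2,\ J),\qquad b=(z_2-B_2,\ B_1-z_1,\ I).
$$
Along $\ell_\infty$ the complex is a vector bundle in degree $0$, framed by $C$.
We use the following facts, cf. Chapters 2--3 of \cite{Na} and Section 5 of
\cite{BFG}. Fix a basis of $C$ and let $V$ have rank $c$.

The stack of ADHM data is equivalent to the stack of framed complexes with
$c_2=c$ whose fibers have torsion free $\cH^0$, finite length $\cH^1$ and no
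other cohomology. Its good moduli space $\cU^c$ is affine. The geometric points
of $\cU^c$ are the pairs $(F,\xi)$, with $F$ a framed vector bundle and $\xi$ an
effective cycle on $\bA^2$ of degree $c-c_2(F)$; framed bundles form an open
subscheme. A complex which is an extension of a bundle $F$ by $\cH[-1]$, with
$\cH$ of finite length, maps to $F$ together with the cycle of $\cH$. This
applies to a torsion free sheaf $E$, with $F=E^{\vee\vee}$, and to the complex
of Lemma \ref{push}.

Let $\Dil$ be the group of transformations $z\mapsto\lambda z+z_0$ of $\bA^2$.
It fixes $\ell_\infty$ pointwise and acts on ADHM data by
$$
(B_1,B_2,I,J)\mapsto(\lambda B_1+z_{0,1},\ \lambda B_2+z_{0,2},\ \lambda I,\
\lambda J).
$$
For $c>0$ we have $\cU^c=\bA^2\times\cU^c_0$, where $\cU^c_0$ is defined by
$\mathrm{tr}\,B_i=0$. Scaling makes $\cU^c_0$ a cone with vertex $c[0]$. A point
of $\cU^c$ is called \textit{concentrated} if it has the form $c[z]$, i.e. if it
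projects to the vertex.

We also use Theorem A.8 of \cite{AHH}:

\medskip
\noindent
(L) \textit{If a finite type stack with affine diagonal has a good moduli space,
then a $K$-point of the stack whose image extends to $R$ extends to $R$ itself,
after a finite extension.}

\subsection{The next bubble}

Let $E$ be a punctured vector bundle on a smooth surface $Y$ over $R$, and
$\bar E$ its reflexive extension. Then $\bar E$ is flat over $R$ and $\bar E_k$
is torsion free. The \textit{defect} $\delta(p)$ is the length of
$\bar E_k^{\vee\vee}/\bar E_k$ at $p$. It is additive in direct sums, it is
unchanged by extensions of $R$, and it vanishes exactly when $\bar E$ is locally
free at $p$. If sections $p_1,\dots,p_n$ of $Y$ are also given, the
\textit{weight} $w(p)$ is $\delta(p)$ plus the number of sections through $p$.

A \textit{configuration} is a framed vector bundle $E_K$ on $\bP^2_K$ with points
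$p_1,\dots,p_n\in\bA^2(K)$. It defines the point $u=(E_K,\sum[p_i])$ of
$\cU^N(K)$, where $N=c_2(E_K)+n$. We call it \textit{integral} if $E_K$ extends
to a framed punctured bundle on $\bP^2_R$ and all $p_i$ lie in $\bA^2(R)$.

\begin{lemma}
\label{rescale}
(i) A configuration is integral after a finite extension if and only if
$u\in\cU^N(R)$. The reduction of $u$ is then
$(\bar E_k^{\vee\vee},\sum w(p)[p])$.

(ii) Suppose $N>0$ and $u$ is not concentrated. After a finite extension there
is $h\in\Dil(K)$, unique up to $\Dil(R)$, which makes the configuration integral
with non-concentrated reduction. If $u$ is already integral with reduction
$N[0]$, then $h(z)=(z-\sigma)/t$ with $\sigma$ and $t$ zero modulo $\varpi$.
\end{lemma}
\textit{Proof.} (i) For an integral configuration, $\bar E$ is a flat family of
framed torsion free sheaves. So it gives an $R$-point of $\cU^{N-n}$, and the
formula for the reduction follows. Conversely, the direct sum map
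$\cU^{N-n}\times(\bA^2)^n\to\cU^N$ is finite, being a homogeneous map of cones
for which the preimage of the vertex is the vertex. Hence if $u$ is integral, so
are the $p_i$ and the point defined by $E_K$. By (L), the ADHM datum of $E_K$
extends to $R$. Its complex is a vector bundle on the generic fiber and along
$\ell_\infty$, so it defines a framed punctured bundle.

(ii) Write $u=(\sigma,u_0)\in\bA^2\times\cU^N_0$. Let $f_j$ be homogeneous
generators of positive degree for the functions on $\cU^N_0$. Not all $f_j(u_0)$
vanish. Choose $t$ with
$$
\mathrm{val}(t)=\min_j\ \mathrm{val}(f_j(u_0))/\deg f_j .
$$
Then $t^{-1}u_0$ is integral and does not reduce to the vertex, and no other
value of $\mathrm{val}(t)$ has this property. Now use (i). $\square$

\bigskip
\noindent
If the reduction is not concentrated, then all weights are less than $N$.
Moreover, either $\bar E_k^{\vee\vee}$ is nontrivial or at least two points have
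positive weight. The next lemma makes this applicable to any singularity.

\begin{lemma}
\label{local}
Let $E$ be a punctured vector bundle on a smooth surface $Y$ over $R$, with
defect $\delta$ at $p$. Let $z:Y\to\bA^2_R$ be \'etale coordinates near $p$ with
$z(p)=0$. There is a framed vector bundle $E'$ on $\bP^2_R\setminus\{0\}$ with
$c_2(E'_K)=\delta$, such that $E$ and $z^*E'$ become isomorphic near $p$ after
adding trivial summands.
\end{lemma}
\textit{Proof.} If $\delta=0$ take $E'=\cO$. In general let $(A,\fm)$ be the
local ring of $Y$ at $p$, which is regular of dimension three. The reflexive
module $\bar E^\vee$ has projective dimension at most one. Dualizing a
resolution gives an exact sequence
$$
0\to\bar E\to A^{m}\to A^{m'}\to Q\to0
$$
with $Q$ of finite length. Thus $H^1_\fm(\bar E)=0$ and $H^2_\fm(\bar E)=Q$.
Therefore $\bar E_k^{\vee\vee}/\bar E_k=H^1_\fm(\bar E_k)$ is the kernel of
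$\varpi$ on $Q$, and $\dim Q/\varpi Q=\delta$.

Choose a surjection $V\to Q$ from a free $R$-module of rank $\delta$, and let
$\iota:V'\to V$ be its kernel. Lift the action of $z_1,z_2$ on $Q$ to
endomorphisms $B_1,B_2$ of $V$. Their commutator takes values in $V'$, so
$$
C=V'\oplus V,\qquad I=(\iota,0),\qquad J=(-[B_1,B_2],\ \mathrm{id})
$$
is an ADHM datum over $R$. The map $a$ is injective at every point, and the
cokernel of $b$ is $Q$. So the cohomology $E'$ is a framed bundle away from the
closed point $0$, with $c_2(E'_K)=\delta$. On $\bA^2_R$ the image of $a$ is a
complement to $V^2\oplus V'$. Hence $E'$ is the kernel of
$$
(z_2-B_2,\ B_1-z_1,\ \iota):\ (V^2\oplus V')\otimes\cO\to V\otimes\cO,
$$
which is another presentation of $Q$. Schanuel's lemma finishes the proof.
$\square$

\section{Stable reduction.}

Let $Y$ be a smooth surface over $R$, with a punctured $G$-bundle $P$ and
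distinct sections $p_1,\dots,p_n$.

\bigskip
\noindent
\textbf{Definition.} A \textit{model} of $(Y,P,p_i)$ is an iterated expansion
$W\to Y$ with nonzero parameters, such that the $p_i$ lift to disjoint sections
of the smooth locus, and $P$ extends to a bundle on all of $W$ which is trivial
on the double lines. A point of $Y_k$, or of one of the planes, is
\textit{special} if a bubble is attached there or a section passes through it.
The model is \textit{stable} if each plane on which the bundle is trivial has at
least two special points.

\bigskip
\noindent
By Lemma \ref{poles}(ii) the extension of $P$ to a given $W$ is unique, and it
exists as soon as the extension of $E$ does.

\begin{prop}
\label{exists}
After a finite extension of $R$ there is a stable model. Its special points on
$Y_k$ are exactly the points of positive weight.
\end{prop}
\textit{Proof.} Call a point $p$ bad if $\delta(p)>0$ or at least two sections
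pass through $p$. There are finitely many bad points and we treat them
separately, by induction on the weight $N=w(p)$.

Choose $z$ and $E'$ as in Lemma \ref{local}. The defect of $E'$ at $0$ is
$\delta(p)=c_2(E'_K)$. So $E'_K$ and the images of the sections through $p$ form
an integral configuration with reduction $N[0]$. It is not concentrated over
$K$, as $p$ is bad. Lemma \ref{rescale}(ii) gives $h(z)=(z-\sigma)/t$ and a
framed punctured bundle $E''$ on $\bP^2_R$ which extends $h_*E'_K$, such that the
new configuration has non-concentrated reduction.

The base ideal of the rational map $h$ is $(z_1-\sigma_1,z_2-\sigma_2,t)$. Hence
$h$ extends to a morphism
$$
q:\bP^2_R[\sigma,t]\to\bP^2_R .
$$
This morphism is the identity on $\ell_\infty$. It maps the new plane
isomorphically to $\bP^2_k$, the double line to the line at infinity, and the
rest of the special fiber into that line. Near the affine part of the new plane
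it is an isomorphism. Thus $q^*E''$ is a punctured bundle, trivial on the double
line. Outside the new plane it is a framed extension of $E'_K$, so it coincides
with $E'$ by Lemma \ref{poles}(i).

Lift $\sigma$ to a section of $Y$ through $p$ and pull back along $z$. We see
that $E\oplus\cO^{m}$, for some $m$, extends to a punctured bundle on
$Y[\sigma,t]$ which is trivial on the double line. By Lemma \ref{poles}(ii) the
direct sum decomposition extends, and the second summand stays trivial. A direct
summand of a trivial bundle on $\bP^1$ is trivial. So $E$ itself extends in the
same way, and near the new plane it agrees with $q^*E''$ up to trivial summands.

The sections through $p$ now meet the affine part of the new plane. All weights
on this plane are less than $N$, so the induction hypothesis applies to its bad
points. In the resulting model the special points of the plane are its points of
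positive weight. Since the reduction is not concentrated, either there are two
of them or the bundle on the plane is nontrivial. $\square$

\begin{prop}
\label{unique}
Any two stable models are isomorphic over $Y$.
\end{prop}
\textit{Proof.} By a \textit{jet} we mean a point of $Y(R/\varpi^m)$, $m\geq1$,
viewed as a closed subscheme of $Y$. A nonempty intersection of two distinct
jets or sections is a jet. For $t\neq0$ in the maximal ideal, $Y[\sigma,t]$ is
the blow-up of the jet $\beta=\sigma\bmod t$. Jets of the chart with coordinates
$(z-\sigma)/t$ correspond to the jets $\beta'$ of $Y$ which strictly contain
$\beta$. The pullback of the ideal of $\beta'$ is the product of the exceptional
ideal and the ideal of the corresponding jet. A section which meets $\beta$
without containing it lifts to a section meeting the double line.

By induction, the iterated expansions with nonzero parameters are exactly the
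blow-ups $Y_\Sigma$ of the products of the ideals of $\beta\in\Sigma$, where
$\Sigma$ is a finite set of jets closed under nonempty intersections. The planes
are indexed by $\Sigma$, and inclusion of jets is the order of the tree. The
$p_i$ lift to disjoint sections of the smooth locus if and only if
$\Sigma\cup\{p_i\}$ is closed under nonempty intersections.

If $\Sigma\subset\Sigma'$ there is a morphism $Y_{\Sigma'}\to Y_\Sigma$, which is
birational on the old components. The plane of a jet
$\beta\in\Sigma'\setminus\Sigma$ is mapped to a point or into a double line. To
see this, pass to the chart of the largest member of $\Sigma$ contained in
$\beta$, if there is one. In that chart, either $\beta$ misses all remaining
members of $\Sigma$, and its plane is contracted to a point; or $\beta$ meets a
smallest one $\beta_1$ without containing it. In the second case a general
section containing $\beta$ lifts to a section meeting the double line of
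$\beta_1$, so the plane maps into this line. It follows that the pullback of a
bundle trivial on the double lines is trivial on the new planes and on all
double lines.

Now let $\Sigma_1,\Sigma_2$ give stable models, and let $\Sigma'$ be the closure
of their union under nonempty intersections. By Lemma \ref{poles}(ii) the two
pullbacks to $Y_{\Sigma'}$ agree. So the set $\Sigma^+$ of jets on whose planes
the bundle is nontrivial is the same for $\Sigma_1$ and $\Sigma_2$. By stability,
every member of $\Sigma_j\setminus\Sigma^+$ has two immediate successors in
$\Sigma_j\cup\{p_i\}$. Hence it is the intersection of two maximal elements, and
these belong to $\Sigma^+\cup\{p_i\}$. Thus $\Sigma_j$ consists of $\Sigma^+$ and
the nonempty intersections of two distinct members of $\Sigma^+\cup\{p_i\}$.
This does not depend on $j$. $\square$

\bigskip
\noindent
\textit{Proof of Theorem \ref{main}(ii).} The generic fiber may itself have
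bubbles. After a finite extension it is an iterated expansion over $K$. Cutting
it along the double lines and blowing down, we get $X_K$ and some planes $Y_v$.
Each carries a $G$-bundle and marked points at which the next planes are
attached. The given object of $F_G(R)$ extends the bundle on $X_K$ to a punctured
bundle on $X_R$, and the marked points of $X_K$ extend to sections.

We describe all possible extensions. Since $R$ is strictly henselian, a family
of trees over $R$ is an iterated expansion. The steps with parameter zero
correspond to the planes $Y_v$. Later centers avoid the double lines, so we can
cut along the lines created in these steps and blow them down. The pieces are
iterated expansions, with nonzero parameters, of $X_R$ and of copies of
$\bP^2_R$. Conversely, such pieces can be glued along $\ell_\infty$ and the
blow-ups of the marked sections. A stable extension is therefore the same as the
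following data, chosen starting from the root.

(a) A stable model of $X_R$ with its punctured bundle and sections.

(b) For a plane $Y_v$ attached at a section of a model already chosen, trivialize
the normal bundle of that section and the $G$-bundle along it. This identifies
the attaching line with $\ell_\infty$ and frames the bundle on $Y_v$. The
isomorphisms $Y_v\simeq\bP^2_K$ extending this identification form a torsor under
$\Dil(K)$. We must choose one, up to $\Dil(R)$, for which the configuration on
$Y_v$ is integral, and then a stable model of the resulting framed punctured
bundle with sections. In addition $\bP^2_k$ itself must carry a nontrivial bundle
or two special points.

By Propositions \ref{exists} and \ref{unique}, the stable models in (a) and (b)
exist and are unique, and the last condition in (b) says that the reduction is
not concentrated. The configuration on $Y_v$ is not concentrated, by stability
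of the generic fiber. So Lemma \ref{rescale}(ii) gives exactly one admissible
isomorphism up to $\Dil(R)$. By Lemma \ref{poles}(i) the framed extension of the
vector bundle is unique and the $G$-structure extends to it.

This proves existence, and shows that an isomorphism of generic fibers which
extends in $F_G$ extends to every piece. The extensions agree on the gluing lines
and are unique, because everything is flat over $R$. $\square$

\bigskip
\noindent
\textbf{Remark.} By construction, the bubbles of the limit lie only over the
punctures and over the specializations of the bubbles of the generic fiber.

\section{Framed bundles and positivity.}

Take $X=\bP^2$. Let $\tU^c_G$ be the stack of stable bubble bundles of total
charge $c$ with no bubbles over $\ell_\infty$, together with a framing. By Lemma
\ref{push}, the complex $R\pi_*E$ defines a morphism $\tU^c_G\to\cU^c$ which
sends $(W,P)$ to $(E_0,\xi)$.

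\begin{prop}
\label{framed}
$\tU^c_G$ is a Deligne--Mumford stack, smooth over $\fT$ and proper over
$\cU^c$.
\end{prop}
\textit{Proof.} The obstructions over $\fT$ lie in
$H^2(W,\ad P(-\ell_\infty))$, which vanishes by Lemma \ref{push} and
\eqref{vanish}. There are at most $2c$ bubbles, and the bundles on the components
are framed bundles of charge at most $c$. So the stack is of finite type.

Suppose that the image in $\cU^c$ of a $K$-point is integral. By Lemma
\ref{rescale}(i), $E_0$ extends to a framed punctured bundle and the points of
$\xi$ are integral. The $G$-structure extends by Lemma \ref{poles}(i). Theorem
\ref{main}(ii) and the preceding remark now give a limit in $\tU^c_G$. A framed
isomorphism between the generic fibers of two limits extends in $F_G$ by Lemma
\ref{poles}(i), and so it extends by Theorem \ref{main}(ii). This is the
valuative criterion of properness. The stabilizers are proper and affine, hence
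finite. $\square$

\bigskip
\noindent
We call a line bundle on a separated Deligne--Mumford stack ample if a power of
it descends to an ample bundle on the coarse space. For proper stacks this can
be tested on a finite cover, and relative ampleness can be tested on fibers.

For $c>0$ let $\cP_c$ be the quotient by $\Gm$ of the preimage in $\tU^c_G$ of
the punctured cone $\cU^c_0\setminus\{c[0]\}$. It is proper over the quotient of
the punctured cone, which is a closed substack of a weighted projective stack.
We denote by $\cO(1)$ the pullback of its ample generator. The stack $\cP_c$
parametrizes the possible branches $W_\ell$ with $c(\ell)=c$. Indeed, a point of
$\cU^c$ is non-concentrated exactly when the first plane is stable as a bubble,
and the condition $\mathrm{tr}\,B_i=0$ removes the translations.

Given a $G$-bundle $P_0$ on a surface and a cycle $\xi=\sum c_i[p_i]$ with
distinct $p_i$, choose bases of the tangent spaces and trivializations of $P_0$
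at the $p_i$. Gluing along $\ell_\infty$ defines a morphism
\begin{equation}
\label{glue}
\gamma:\prod_i\cP_{c_i}\to\cB_G .
\end{equation}
Its image consists of all stable bubble bundles with root $P_0$ and bubble cycle
$\xi$. If $P_0$ is given a framing which kills its automorphisms, then $\gamma$,
as a map to framed objects, is injective on isomorphism classes.

\begin{lemma}
\label{ample}
There are positive integers $a_1,a_2,\dots$, depending only on $G\subset GL(r)$,
such that the line bundle
$$
\cL=\cO\Big(-\sum_m a_mD_m\Big)
$$
has ample pullback under every gluing morphism \eqref{glue}.
\end{lemma}
\textit{Proof.} Consider the double line at $p_i$. By \eqref{node}, the conormal
line of its branch is generated by $dz_1\otimes d(1/z_1')$, where $z_1$ is a
coordinate on the surface and $z_1'$ is the corresponding coordinate on the
plane. When the plane is scaled by $\lambda$, this generator is multiplied by
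$\lambda^{-1}$. So the invariant sections of its $m$-th power are the functions
homogeneous of degree $m$, and the conormal line bundle is $\cO(1)$. All other
double lines over $p_i$ have $c(\ell)<c_i$ by \eqref{stable}. Hence
$\gamma^*\cL$ is the external product of the bundles $\cL_{c_i}$, where
$$
\cL_c=\cO(a_c)\otimes\cO\Big(-\sum_{m<c}a_mD_m\Big)\quad\textrm{on }\cP_c .
$$

Suppose $a_1,\dots,a_{c-1}$ have been chosen so that $\cL_j$ is ample for $j<c$.
A non-concentrated point $(E_0,\sum c_i[p_i])$ of $\cU^c$ has all $c_i<c$. By
\eqref{vanish} there is at most one $G$-structure on $E_0$ compatible with the
framing. So the fiber of $\tU^c_G$ over this point, if nonempty, is finitely
covered by $\prod\cP_{c_i}$. Therefore $\cO(-\sum_{m<c}a_mD_m)$ is relatively
ample for the map from $\cP_c$ to the weighted projective stack. It follows that
$\cL_c$ is ample for $a_c$ large. $\square$

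\bigskip
\noindent
\textit{Proof of Theorem \ref{resolution}.} By Propositions \ref{trees} and
\ref{framed}, $\tU^c_G$ is smooth and $Bun^c_G$ is the dense complement of a
normal crossing divisor. This open set is the preimage of the locus of vector
bundles in $\cU^c$. Its map to that locus is proper. It is also a monomorphism,
since by \eqref{vanish} a section of $\Theta_E$ is determined, in any family, by
its restriction to $\ell_\infty$. So it is a closed immersion. Hence $\tU^c_G$
maps onto $\cU^c_G$, isomorphically over $Bun^c_G$. The fibers are finitely
covered by gluing morphisms, so $\cL$ is relatively ample by Lemma \ref{ample}.
Equivariance is clear from the construction. $\square$

\section{Slope semistable bundles.}

In the rest of the paper $G$ is semisimple, so $G\subset SL(r)$. A $G$-bundle on
$X_s$ is slope stable (semistable) if $\deg\ad P_Q<0$ (respectively $\leq0$) for
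every reduction $P_Q$ to a proper parabolic subgroup, defined outside a finite
set. Semistability of $P$ is equivalent to that of $E$ and to that of $\ad P$,
cf. \cite{RR}.

\subsection{Complexes and their sections}

Let $\cM$ be the stack of complexes on the fibers of $X\to S$, with numerical
Chern character $(r,0,-c)$, which have slope semistable torsion free $\cH^0$,
finite length $\cH^1$ and no other cohomology. Up to shift these are the
semistable objects for a Bridgeland stability condition on the vertical wall. We
use the following results.

\medskip
\noindent
(M1) \textit{$\cM$ is open in the stack of complexes and of finite type over
$S$. It has a good moduli space $M$ which is proper over $S$} (\cite{BLM},
Theorems 1.3 and 1.4, based on \cite{AHH}). \textit{If $S$ is a point, $M$ is
projective} (\cite{Ta}, Theorem 6.9).

\medskip
\noindent
(M2) \textit{On a geometric fiber, each object has a Jordan--H\"older filtration
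whose factors are slope stable vector bundles of degree zero and complexes
$\cO_p[-1]$. The direct sum of the factors is the closed point in the fiber of
$\cM\to M$ through this object} (\cite{Ta}).

\medskip
\noindent
By Lemma \ref{push}, $R\pi_*E$ lies in $\cM$ exactly when the root is slope
semistable and the total charge is $c$. So $\cB^\mu$ is open in $\cB_G$ and we
have a morphism
$$
f:\cB^\mu\to M .
$$
The factors of $R\pi_*E$ are those of $E_0$, together with the $\cO_p[-1]$ with
multiplicities given by $\xi$. By Bogomolov's inequality $0\leq c_2(E_0)\leq c$.
Hence the roots are bounded and the degree of $\xi$ is at most $c$. Since the
$\cP_m$ are of finite type, the gluing description shows that $\cB^\mu$ is of
finite type.

An object of $\cM$ is called \textit{regular at} a point $x$ if $\cO_x[-1]$ is
not one of its factors. It is then a vector bundle near $x$.

\begin{lemma}
\label{point}
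Let $\Xi$ be a representation of $GL(r)\times GL(r)$. For two objects
$\cE,\cE'$ of $\cM$ denote by $\Xi_{\cE,\cE'}$ the associated bundle on the open
set where both are vector bundles.

(i) If $\cE,\cE'$ are $k$-points regular at $x$, a nonzero section of
$\Xi_{\cE,\cE'}$ does not vanish at $x$.

(ii) Let $\cE,\cE'$ be $R$-points whose special fibers are regular at a section
$x\in X(R)$. A section of $\Xi_{\cE,\cE'}$ over the generic fiber extends to the
special fiber if its value at $x$ is integral.
\end{lemma}
\textit{Proof.} (i) We may assume that $\Xi$ is a tensor product of standard
representations and their duals. Tensor products of polystable bundles are
polystable (\cite{HL}, Theorem 3.2.11). So outside a finite set not containing
$x$, the bundle has a filtration whose quotients are restrictions of polystable
bundles of degree zero on the whole surface. A nonzero section has a nonzero
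leading term in one of these, and such a term vanishes nowhere.

(ii) If $s$ had a pole of order $m>0$, the reduction of $\varpi^ms$ would
contradict (i). $\square$

\subsection{Semistable reduction of the root}

For a fixed surface the next statement follows from Theorem \ref{main} and a
theorem of Balaji \cite{Bal}. We need it in families, and give a short proof
using the flat closure method of Balaji and Seshadri \cite{BS}.

\begin{prop}
\label{closed}
Every $K$-point of $\cB^\mu$ lying over an $R$-point of $S$ extends to an
$R$-point of $\cB^\mu$, after a finite extension.
\end{prop}
\textit{Proof.} By Theorem \ref{main}(ii) it suffices to extend the root to a
punctured bundle with slope semistable special fiber. So, changing $c$, we may
assume that we are given a $G$-bundle $P$ on $X_K$. By (M1) and (L), $E$ extends
to an $R$-point $\cE$ of $\cM$. Choose a section $x\in X(R)$ at which $\cE_k$ is
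regular, and trivialize $P$ at $x_K$. The fiber of $\cE$ at $x$ becomes a lattice
$\Lambda\subset K^r$.

\medskip
\noindent
\textit{Step 1.} Let $\cG$ be the closure of $G_K$ in $SL(\Lambda)$. It is a flat
group scheme, hence smooth, as the residue characteristic is zero. The bounded
group $\cG(R)$ fixes a point of the Bruhat--Tits building \cite{Ti}, and so it
fixes the barycenter of a facet. Over a sufficiently ramified extension $R'$ this
rational point is a translate of the standard vertex. Changing the
trivialization of $P$, we get $\cG(R)\subset G(R')$.

The matrix coefficients of the standard representation are now integral on
$\cG(R)$. Since $\cG(R)\to\cG(k)$ is onto and $\cG_k$ is reduced, they have no
poles on $\cG_{R'}$. Renaming $R'$ as $R$, we conclude that $\Lambda'=R^r$ is a
representation of $\cG$.

\medskip
\noindent
\textit{Step 2.} The coaction embeds $\Lambda'$ in $R[\cG]^{\oplus r}$, as a
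direct summand of $R$-modules. Let $\Xi$ be the sum of $r$ copies of the space of
polynomials of degree $\leq m$ on $\mathrm{End}(\Lambda)$, with $GL(\Lambda)$
acting by translation. For large $m$ the image of $\Xi\to R[\cG]^{\oplus r}$
contains $\Lambda'$. Let $\Xi_1$ be the preimage of $\Lambda'$ and $\Xi_2$ the
kernel. These are saturated $\cG$-submodules of $\Xi$, and
$\Xi_1/\Xi_2=\Lambda'$.

A generator of $\det\Xi_i$ is $G$-invariant, because $G$ is semisimple. It
defines a nowhere vanishing decomposable section of an exterior power of
$\Xi_\cE$ over $X_K$, whose value at $x$ is integral and primitive. By Lemma
\ref{point} this section extends, and its zeros form a finite set disjoint from
$x$. Outside a finite set we thus get subbundles
$\cF_2\subset\cF_1\subset\Xi_\cE$ with trivial determinants.

\medskip
\noindent
\textit{Step 3.} The quotient $\cF_1/\cF_2$ is a punctured bundle which extends
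$E$ and has fiber $\Lambda'$ at $x$. Its special fiber is semistable, being a
subquotient of degree zero of a semistable bundle of degree zero. So its
reflexive extension $\cE'$ is an $R$-point of $\cM$. As $M$ is separated,
$\cE_k'$ and $\cE_k$ have the same factors, and $\cE'_k$ is regular at $x$. In
the standard basis of $\Lambda'$ the $G$-structure takes the value $\theta$ at
$x$. By Lemma \ref{point}(ii) it extends to $\cE'$. $\square$

\subsection{Framing at a point}

The device of a frame at one point is borrowed from Simpson \cite{Si}. Let $x$ be
a section of $X\to S$; such sections exist through any point after an \'etale
base change. The objects of $\cM$ which are not vector bundles near $x$ form a
closed substack. Let $M_x$ be the complement of its image in $M$. By (M2), the
preimage $\cM_x$ of $M_x$ consists of the objects regular at $x$. The $M_x$ form
an \'etale cover of $M$.

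Let $\cR\to\cM_x$ be the bundle of frames at $x$. This morphism is affine, so
$\cR$ has a good moduli space $\mathsf{R}$, affine and of finite type over $M_x$,
cf. \cite{Al}. An object of $f^{-1}(M_x)$ has no bubbles over $x$. Let
$Z\to f^{-1}(M_x)$ be the $G$-torsor $P|_x$. We have morphisms
$Z\to\cR\to\mathsf{R}$, and $f^{-1}(M_x)=[Z/G]$.

\begin{prop}
\label{Z}
$Z$ is a Deligne--Mumford stack, proper over $\mathsf{R}$, and $\cL$ is
relatively ample on it.
\end{prop}
\textit{Proof.} Take a $K$-point of $Z$ whose image extends to $\mathsf{R}(R)$.
By (L), the framed complex $R\pi_*E$ extends to an $R$-point $\cE$ of $\cR$. The
$G$-structure has the value $\theta$ at $x$, so it extends by Lemma
\ref{point}(ii). Theorem \ref{main}(ii) gives a limit, which lies in $\cB^\mu$.
Since $M$ is separated, the limit has the same image in $M$ as $\cE$. So it lies
over $M_x$, and the frame of $\cE$ makes it an $R$-point of $Z$. It lifts the
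given point because $\mathsf{R}$ is separated.

An isomorphism between the generic fibers of two $R$-points of $Z$ preserves the
frames. By Lemma \ref{point}(ii), applied to it and to its inverse, it extends in
$F_G$. So it extends by Theorem \ref{main}(ii). Thus $Z\to\mathsf{R}$ is proper,
and the affine stabilizers are finite.

Now consider the fiber over a closed point of $\mathsf{R}$, and let $\cE^*$ be the
closed point of $\cR$ above it. For any closed point $(W,P)$ of this fiber,
$R\pi_*E$ specializes to $\cE^*$. So there is an $R$-point of $\cR$ with generic
fiber $R\pi_*E\otimes K$ and special fiber $\cE^*\otimes k$. Comparing it with
the constant family by Lemma \ref{point}(ii), we see that $E_0$ is isomorphic to
$\cH^0(\cE^*)^{\vee\vee}$ as a bundle framed at $x$. By Lemma \ref{point}(i), the
framed bundle $E_0$ has no automorphisms and at most one compatible
$G$-structure. The cycle $\xi$ is determined by $E_0$ and the factors of
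$\cE^*$.

Hence all points of the fiber have the same framed root and the same bubble
cycle. The fiber is therefore contained in the image of a single gluing morphism
$\prod\cP_{c_i}\to Z$, which is finite on coarse spaces. By Lemma \ref{ample},
$\cL$ is ample on the fiber. $\square$

\section{The moduli space of principal bundles.}

\textit{Proof of Theorem \ref{moduli}.} (i) We have seen that $\cB^\mu$ is of
finite type, and Proposition \ref{closed} shows that it is universally closed
over $S$. As $M$ is separated, $f$ is universally closed too. \'Etale locally on
$M$ our stack is the quotient of a separated Deligne--Mumford stack by $G$, so
its diagonal is affine.

\medskip
\noindent
(ii) Let $\Spec A$ be affine and \'etale over some $M_x$, and let $Z_A$ be the
base change of $Z$. By Proposition \ref{Z}, $\mathsf{Y}=\Spec H^0(Z_A,\cO)$ is of
finite type, $Z_A\to\mathsf{Y}$ is proper and surjective, and $\cL$ is a
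$G$-linearized ample bundle on $Z_A$. Apply geometric invariant theory to the
coarse space of $Z_A$. The algebra
$$
\bigoplus_{m\geq0}A_m,\qquad A_m=H^0(Z_A,\cL^m)^G,
$$
is finitely generated, and its $\mathrm{Proj}$ is a good moduli space for the
open substack of $[Z_A/G]$ where some invariant section of positive degree is
nonzero. The map $[Z_A/G]\to\Spec A_0$ is surjective, and its composition with
$\Spec A_0\to\Spec A$ is universally closed by (i). Hence $A_0$ is finite over
$A$.

Since $A_m$ is the module of sections of $f_*\cL^m$ over $\Spec A$, these
constructions glue. Let $\cB^{ss}$ be the locus where some local section of
$f_*\cL^m$, $m>0$, is nonzero. It has the good moduli space
$$
\overline{M}=\mathrm{Proj}_M\bigoplus_{m\geq0}f_*\cL^m,
$$
which is projective over $M$. By (M1), $\overline{M}$ is proper over $S$, and
projective if $S$ is a point.

Let $\zeta$ be a closed point of $Z_A$ with slope stable root $P_0$, and $y$ its
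image in $\mathsf{Y}$. We claim that $\lim_{t\to0}\lambda(t)y$ does not exist for
any nontrivial cocharacter $\lambda$ of $G$. Suppose it does. After replacing
$\lambda$ by a multiple, the orbit map $t\mapsto\lambda(t)\zeta$ extends to
$\bA^1\to Z_A$, by properness. The extension is equivariant, since $Z_A$ has
finite diagonal and $\Gm\times\bA^1$ is normal. We obtain a $\Gm$-equivariant
family in $\cB^\mu$ over $\bA^1$. Its bubbles lie over $F\times\bA^1$ for a
finite set $F\subset X_s$.

By the Rees construction, this family gives a reduction $P_Q$ of $P_0$ over
$X_s\setminus F$ to the proper parabolic subgroup defined by $\lambda$. The
adjoint bundle of the root at $t=0$ is the associated graded of the
corresponding filtration of $\ad P_0$. It is semistable of degree zero, so each
graded piece has degree zero. Then $\deg\ad P_Q=0$, contradicting stability. The
claim follows.

By the Hilbert--Mumford criterion, $y$ lies in the open set $\mathsf{Y}^s$ of
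points with closed orbit and finite stabilizer. The stack $[\mathsf{Y}^s/G]$ is
Deligne--Mumford and proper over an open subset of $\Spec A_0$. Over this subset
the same is true of $[Z_A/G]$, and $\cL$ is relatively ample. So over this
subset every point belongs to $\cB^{ss}$, and $\overline{M}$ is the coarse space.
This proves (ii).

\medskip
\noindent
(iii) Let $\cF$ be coherent on $\cB^\mu$. The sections of $R^if_*\cF$ over
$\Spec A$ are $H^i(Z_A,\cF)^G$. The module $H^i(Z_A,\cF)$ is coherent on
$\mathsf{Y}$, so its invariants are finite over $A_0$, hence over $A$. These
modules vanish for $i$ larger than a bound independent of $\cF$. As $M$ is proper
over $S$, the direct image from $\cB^\mu$ to $S$ has finite cohomological
dimension and preserves bounded complexes with coherent cohomology.

Since $\mathbf{B}^\mu$ is quasi-smooth and of finite type, a perfect complex on
it has finitely many nonzero cohomology sheaves, and they are coherent on
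$\cB^\mu$. Its direct image is therefore a perfect complex on the smooth variety
$S$. The direct image commutes with base change, and the derived fiber over $s$
is the stack $\mathbf{B}^\mu_s$ attached to $X_s$. So the Euler characteristic is
finite and constant. $\square$

\begin{cor}
Let $\cB'$ be an open and closed substack of $\cB^\mu$.

(i) If all roots occurring in $\cB'$ are slope stable, then $\cB'$ is a
Deligne--Mumford stack, proper over $S$. Its fibers have projective coarse spaces
and carry deformation invariant virtual fundamental classes of dimension
$-\chi(W,\ad P)$.

(ii) If $K_{X_s}\cdot H<0$, then $\cB'_s$ is smooth, and the bundles on $X_s$
form the complement of a normal crossing divisor.
\end{cor}
\textit{Proof.} Part (i) follows from Theorem \ref{moduli}(ii), the obstruction
theory of Theorem \ref{main}(i), and \cite{BF}. In (ii), $H^2(X_s,\ad P_0)$ is
dual to $H^0(X_s,\ad P_0\otimes K_{X_s})$, which vanishes by semistability.
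$\square$

\bigskip
\noindent
\textbf{Remark.} Hekking, Rydh and Savvas \cite{HRS} attach to a quasi-smooth
derived stack with affine diagonal and proper good moduli space a proper
quasi-smooth Deligne--Mumford stack, without changing the stable locus. By
Theorems \ref{main} and \ref{moduli} their construction applies to $\cB^{ss}$.
So even when strictly semistable roots occur, the slope stable $G$-bundles of
given charge on a surface form an open substack of a proper Deligne--Mumford
stack with a virtual fundamental class. None of our theorems depends on this
remark.

\bigskip
\noindent
\textbf{Remark.} The stacks $\cB_G$, $\cB^\mu$ and the numbers in Theorem
\ref{moduli}(iii) involve no auxiliary choices; the representation of $G$ serves
only to label unions of components by their charge. The substack $\cB^{ss}$ is
defined using the integers $a_m$. In the obstructed case we do not claim that
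bundles without bubbles are dense. Nor do we compare the invariants obtained here
with those of gauge theory or, in type A, with those of \cite{Mo}.

\begin{thebibliography}{BLM}

\bibitem[Al]{Al} J. Alper, Good moduli spaces for Artin stacks, Ann. Inst.
Fourier 63 (2013).

\bibitem[AHH]{AHH} J. Alper, D. Halpern-Leistner, J. Heinloth, Existence of
moduli spaces for algebraic stacks, Invent. Math. 234 (2023).

\bibitem[Bal]{Bal} V. Balaji, Principal bundles on projective varieties and the
Donaldson--Uhlenbeck compactification, J. Differential Geom. 76 (2007).

\bibitem[BS]{BS} V. Balaji, C. S. Seshadri, Semistable principal bundles I,
J. Algebra 258 (2002).

\bibitem[B1]{B1} V. Baranovsky, Bundles on non-proper schemes: representability,
arXiv:0810.0091.

\bibitem[B2]{B2} V. Baranovsky, Uhlenbeck compactification as a functor,
arXiv:1402.5685.

\bibitem[BLM]{BLM} A. Bayer, M. Lahoz, E. Macr\`i, H. Nuer, A. Perry,
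P. Stellari, Stability conditions in families, Publ. Math. IH\'ES 133 (2021).

\bibitem[BF]{BF} K. Behrend, B. Fantechi, The intrinsic normal cone, Invent.
Math. 128 (1997).

\bibitem[BFG]{BFG} A. Braverman, M. Finkelberg, D. Gaitsgory, Uhlenbeck spaces
via affine Lie algebras, in: The unity of mathematics, Progr. Math. 244 (2006).

\bibitem[C]{C} B. Chen, A smooth compactification of moduli space of instantons
and its application, arXiv:math/0204287.

\bibitem[Fe]{Fe} P. Feehan, Geometry of the ends of the moduli space of
anti-self-dual connections, J. Differential Geom. 42 (1995).

\bibitem[FM]{FM} W. Fulton, R. MacPherson, A compactification of configuration
spaces, Ann. of Math. 139 (1994).

\bibitem[GS]{GS} T. G\'omez, I. Sols, Moduli space of principal sheaves over
projective varieties, Ann. of Math. 161 (2005).

\bibitem[HP]{HP} D. Halpern-Leistner, A. Preygel, Mapping stacks and categorical
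notions of properness, Compos. Math. 159 (2023).

\bibitem[HRS]{HRS} J. Hekking, D. Rydh, M. Savvas, Stabilizer reduction for
derived stacks and applications to sheaf-theoretic invariants, arXiv:2209.15039.

\bibitem[Ho]{Ho} G. Horrocks, Vector bundles on the punctured spectrum of a local
ring, Proc. London Math. Soc. 14 (1964).

\bibitem[HL]{HL} D. Huybrechts, M. Lehn, The geometry of moduli spaces of
sheaves, 2nd ed., Cambridge Univ. Press, 2010.

\bibitem[KKO]{KKO} B. Kim, A. Kresch, Y.-G. Oh, A compactification of the space
of maps from curves, Trans. Amer. Math. Soc. 366 (2014).

\bibitem[Li]{Li} J. Li, Algebraic geometric interpretation of Donaldson's
polynomial invariants, J. Differential Geom. 37 (1993).

\bibitem[MTT]{MTT} D. Markushevich, A. S. Tikhomirov, G. Trautmann, Bubble tree
compactification of moduli spaces of vector bundles on surfaces, Cent. Eur. J.
Math. 10 (2012); arXiv:1110.6525.

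\bibitem[Mo]{Mo} T. Mochizuki, Donaldson type invariants for algebraic surfaces,
Lecture Notes in Math. 1972, Springer, 2009.

\bibitem[Na]{Na} H. Nakajima, Lectures on Hilbert schemes of points on surfaces,
Univ. Lecture Ser. 18, AMS, 1999.

\bibitem[RR]{RR} S. Ramanan, A. Ramanathan, Some remarks on the instability flag,
T\^ohoku Math. J. 36 (1984).

\bibitem[Sch]{Sch} A. Schmitt, Singular principal bundles over
higher-dimensional manifolds and their moduli spaces, IMRN (2002).

\bibitem[Si]{Si} C. Simpson, Moduli of representations of the fundamental group
of a smooth projective variety I, Publ. Math. IH\'ES 79 (1994).

\bibitem[Ta]{Ta} T. Tajakka, Uhlenbeck compactification as a Bridgeland moduli
space, IMRN (2023); arXiv:2007.12237.

\bibitem[Tau]{Tau} C. Taubes, A framework for Morse theory for the Yang--Mills
functional, Invent. Math. 94 (1988).

\bibitem[Ti]{Ti} J. Tits, Reductive groups over local fields, Proc. Sympos. Pure
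Math. 33, part 1 (1979).

\bibitem[Tr]{Tr} G. Trautmann, A Kirwan blow-up and trees of vector bundles,
arXiv:1611.02128.

\end{thebibliography}

\end{document}
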